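\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\form}{\mathcal{E}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\title{Mixing times of random walk on critical and near-critical\\ dynamical percolation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

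\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine the mixing time of random walk on dynamical site percolation on the triangular torus, at and around the critical density, up to a subpolynomial correction. For side length $N$ and refresh rate $\mu$, the critical mixing time has order $N^{2}\mu^{-48\beta/(48\beta+127)+o(1)}+\mu^{-1}\log N$, where $\beta$ is the resistance exponent of critical percolation. We also locate the critical window and find the exponents on both sides of it. The two main steps are to extend resistance estimates from critical to near-critical clusters, and to bound the spectrum of the generator at every spatial frequency.
\end{abstract}

\tableofcontents

\section{Introduction}

Dynamical percolation describes a disordered medium that is slowly rearranged. A particle in such a medium can travel inside its present cluster, or wait for the cluster to change. Near the critical density the two mechanisms compete, because clusters are large but poorly conducting, and a few updates suffice to merge or split them. Scaling theories for this competition were proposed in the physics literature in the 1980s; see Kerstein and Bug \cite{KB}.

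The mathematical study of the model was started by Peres, Stauffer and Steif \cite{PSS15}, for bond percolation on a torus of side $N$ with edges refreshed at rate $\mu$. They proved that the mixing time has order $N^{2}/\mu$ at each subcritical density. At sufficiently high densities, Peres, Sousi and Steif \cite{PSS20} showed that the walker mixes in time $N^{2}+1/\mu$, up to logarithmic factors. A comparison theorem of Hermon and Sousi \cite{HS} gives the upper bound $O(N^{2}/\mu)$ at every density. At criticality on the triangular lattice, Gu, Jiang, Peres, Shi, Wu and Yang \cite{GJ} bounded the mean squared displacement by $t\mu^{5/132-o(1)}$. For recent results on the diffusivity in high dimensions, see \cite{Sh}. In the plane, these works leave a polynomial gap for the critical mixing time. We close this gap on the triangular lattice, uniformly in the density.

We identify the triangular lattice with $\ZZ^{2}$, where $x$ and $y$ are neighbours if $x-y\in\{\pm(1,0),\pm(0,1),\pm(1,-1)\}$, and write $\TT_{N}=(\ZZ/N\ZZ)^{2}$ for $N\ge3$. We use $|\cdot|$ for the supremum norm, and set $\Lambda_{r}(x)=\{y:|y-x|\le r\}$ and $\Lambda_{r}=\Lambda_{r}(0)$. The outermost layer of a box $\Lambda$ is denoted by $\partial\Lambda$. Under $\PP_{p}$, sites are open independently with probability $p$. The critical density is $1/2$.

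\begin{dfn}[Random walk on dynamical percolation]
Let $p\in(0,1)$ and $\mu\in(0,1]$. Each site is refreshed independently at rate $\mu$, and is then declared open with probability $p$. Write $\omega_{t}$ for the configuration at time $t$. At rate $1$, the walker $X_{t}$ chooses one of its six neighbours uniformly, and jumps there if both that site and its present site are open.
\end{dfn}

On $\TT_{N}$, the chain $(X_{t},\omega_{t})$ is reversible with respect to the product $\nu$ of the uniform measure and $\PP_{p}$. Let $\trel$ be the inverse of its spectral gap. Let $\tmix$ be the first time at which its law is within $1/4$ of $\nu$ in total variation, for every initial state.

Our answer involves the resistance exponent $\beta\in[3/4,4/3]$, whose existence was proved by \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY}: on the incipient infinite cluster, the effective resistance from the origin to distance $n$ is $n^{\beta+o(1)}$. Define
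\begin{equation}\label{eq:D}
L_{p}=|p-\tfrac12|^{-4/3},\qquad
\xi=L_{p}\wedge\mu^{-48/(48\beta+127)},\qquad
D=\begin{cases}\xi^{-\beta},&p\ge1/2,\\ \mu\,\xi^{127/48},&p<1/2,\end{cases}
\end{equation}
with $L_{1/2}=\infty$. Note that $\xi\ge1$ and $\xi^{-\beta}\ge\mu\xi^{127/48}$, with equality when $\xi<L_{p}$.

\begin{thm}\label{thm:main}
For every $a\in(0,1/2)$ and $\eta>0$, there exist $c,C>0$ such that, for all $p\in[a,1-a]$, $\mu\in(0,1]$ and $N\ge3$,
\begin{align}
c\Bigl(\xi^{-\eta}\frac{N^{2}}{D}+\frac{1}{\mu}\Bigr)
&\le\trel\le C\Bigl(\xi^{\eta}\frac{N^{2}}{D}+\frac{1}{\mu}\Bigr),\label{eq:rel}\\
c\Bigl(\xi^{-\eta}\frac{N^{2}}{D}+\frac{\log N}{\mu}\Bigr)
&\le\tmix\le C\Bigl(\xi^{\eta}\frac{N^{2}}{D}+\frac{\log N}{\mu}\Bigr).\label{eq:mix}
\end{align}
\end{thm}

Thus the critical window has width $w=\mu^{36/(48\beta+127)}$, and the three regimes are
\[
D=\begin{cases}
\mu\,(1/2-p)^{-127/36},&p\le1/2-w,\\
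\mu^{48\beta/(48\beta+127)},&|p-1/2|\le w,\\
(p-1/2)^{4\beta/3},&p\ge1/2+w.
\end{cases}
\]
For fixed $p\ne1/2$ the length $\xi$ is bounded, so the theorem is then sharp up to constants. The proof also yields the mean squared displacement in all three regimes.

\begin{cor}\label{cor:msd}
Consider the walk on the whole lattice, with $X_{0}=0$ and $\omega_{0}$ distributed as $\PP_{p}$. With the quantifiers of Theorem \ref{thm:main}, we have $c\xi^{-\eta}Dt\le\EE|X_{t}|^{2}\le C\xi^{\eta}Dt$ for all $t\ge1/\mu$.
\end{cor}

\begin{rem}
The value of $\beta$ is unknown. The bounds on it quoted above place the critical exponent $48\beta/(48\beta+127)$ in $[36/163,64/191]$. We do not remove the factors $\xi^{\pm\eta}$, and we do not treat bond percolation on the square lattice, where the static exponents are not available. Our jump rule asks that both endpoints be open, which makes $\nu$ reversible; the rule stated in \cite{GJ} refers only to the target site.
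\end{rem}

The length $\xi$ has the following meaning. A cluster of diameter $\ell$ has conductance $\ell^{-\beta}$ and volume $\ell^{91/48}$, and it is rearranged at rate $\mu\ell^{3/4}$. The dynamics therefore joins neighbouring clusters by a conductance $\mu\ell^{127/48}$. At criticality, the two conductances agree at $\ell=\xi$.

A diffusion constant describes only the limit of long wavelengths. To bound the mixing time we need more, namely that a wave of frequency $k$ decays at rate at least about $\mu\wedge D|k|^{2}$ for every $k$. We compare the values of an eigenfunction within a cluster by the resistance inequality $|f(x)-f(y)|^{2}\le R(x,y)E(f)$ (see Kigami \cite{Ki}), and between clusters by the noise sensitivity theorem of Garban, Pete and Schramm \cite{GPS10}. Large clusters occupy a vanishing fraction of the lattice, so we must also exclude that the eigenfunction behaves atypically on them. For this we use the estimate by which Schramm and Steif \cite{SS} proved the existence of exceptional times. For the converse bound, we compare the dynamics with static percolation at a slightly higher density. Such comparisons appear in \cite{PSS15,GJ}; ours is variational. Both bounds require resistance estimates away from $p=1/2$. We derive them from \cite{DMMY} by a stability argument in the spirit of Kesten \cite{Ke87} and of \cite{GPS18}.

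Section \ref{sec:perc} collects facts about near-critical percolation, and Section \ref{sec:res} contains the resistance estimates. In Section \ref{sec:waves} we study the generator at each frequency. The main results are deduced in Section \ref{sec:proof}.

\section{Near-critical percolation}\label{sec:perc}

We first list the results that we take from the literature, and then prove two counting lemmas. From now on $p\in[a,1-a]$. Constants $c,C$ may depend on $a$ and on small exponents such as $\eta$, and we ignore the rounding of scales to integers.

\subsection{Known results}

Let $\pi_{1}^{p}(r,R)$ be the probability of an open path from $\Lambda_{r}$ to $\partial\Lambda_{R}$. Let $\pi_{4}^{p}(r,R)$ be the probability of four such paths (arms) that are alternately open and closed. Write $\pi_{j}(R)=\pi_{j}^{1/2}(1,R)$, and let $L(p)$ be Kesten's correlation length. An \emph{$\varepsilon$-resampling} of a configuration refreshes each site independently with probability $\varepsilon$. Besides the Harris, BK and Russo--Seymour--Welsh (RSW) inequalities, we use the following.

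\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} (\cite{Ke87,LSW,No,SW}.) We have $\pi_{j}(R)=R^{-\alpha_{j}+o(1)}$, where $\alpha_{1}=5/48$ and $\alpha_{4}=5/4$, and $L(p)=L_{p}^{1+o(1)}$ as $p\to1/2$. For $1\le r\le R\le L(p)$, we have $\pi_{j}^{p}(r,R)\asymp\pi_{j}(R)/\pi_{j}(r)$. For $p<1/2$, we have $\pi_{1}^{p}(1,R)\le C\pi_{1}(R\wedge L(p))e^{-cR/L(p)}$.
\item\label{P2} (\cite{Ke87,No}.) The probability of a long open crossing of a $3\ell\times\ell$ rectangle differs from its critical value by $o(1)$ if $\ell/L(p)\to0$. It tends to $1$ if $p>1/2$ and $\ell/L(p)\to\infty$.
\item\label{P3} (\cite{Ke86}.) At $p=1/2$, the number of $x\in\Lambda_{\ell}$ joined to $\partial\Lambda_{\ell}(x)$ has second moment at most $C(\ell^{2}\pi_{1}(\ell))^{2}$.
\item\label{P4} (\cite[Corollary 1.2 and its extension to quads]{GPS10}.) Let $p=1/2$ and $\varepsilon\ell^{2}\pi_{4}(\ell)\to\infty$. Then the covariance of the crossing events in \ref{P2} for a configuration and for its $\varepsilon$-resampling tends to $0$.
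\item\label{P5} (\cite{SS}; see also \cite{GPS10}.) There is $\alpha<1$ with the following property. For stationary critical dynamical percolation with refresh rate $1$, the probability that $0$ is joined to $\partial\Lambda_{R}$ at both times $0$ and $t$ is at most $C(1\vee t^{-\alpha})\pi_{1}(R)^{2}$.
\item\label{P6} (\cite[Corollary 1.3]{DMMY}.) Let $S_{\ell}$ be the effective resistance between $0$ and $\partial\Lambda_{\ell}$, with unit conductances between open neighbours. Let $\PP_{\mathrm{IIC}}=\lim_{R}\PP_{1/2}(\,\cdot\mid0\leftrightarrow\partial\Lambda_{R})$. For all $\eta,A>0$,
\[
\PP_{\mathrm{IIC}}\bigl(S_{\ell}\notin[\ell^{\beta-\eta},\ell^{\beta+\eta}]\bigr)\le C_{\eta,A}\,\ell^{-A}.
\]
\end{enumerate}
It follows from \ref{P1} that, uniformly as $n\to\infty$,
\begin{equation}\label{eq:arm}
\pi_{j}^{p}(r,R)\le n^{o(1)}(r/R)^{\alpha_{j}},\qquad1\le r\le R\le C(n\wedge L_{p}).
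\end{equation}

\subsection{Cut sets and arm counts}

\begin{dfn}
Let the random variable $X$ and the number $Y$ depend on an integer $n$ and on further parameters, such as $p$ and a scale. We write $X\prec Y$ if, for all $\eta,A>0$, we have $\PP(X>n^{\eta}Y)\le n^{-A}$ for all large $n$, uniformly in the parameters.
\end{dfn}

This relation is preserved by taking maxima over polynomially many variables, for instance over translates. We use this without comment.

\begin{lem}\label{lem:basic}
The following hold for scales at most $Cn$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $X\prec Y$, and fix $K$. Then the maximum of $X$ over all modifications of the configuration at $K$ or fewer sites of $\Lambda_{Cn}$ is also $\prec Y$.
\item For $\gamma,A>0$ there is $K$ with the following property. If $n$ is large and $n^{\gamma}s\le r\le L_{p}$, then with probability at least $1-n^{-A}$ there is a set of at most $K$ open sites in $\Lambda_{r}\setminus\Lambda_{s}$ that meets every open path from $\Lambda_{s}$ to $\partial\Lambda_{r}$.
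\item For all $p$, the number of open clusters of $\Lambda_{s}$ that meet both $\Lambda_{s/2}$ and $\partial\Lambda_{s}$ is $\prec1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) There are polynomially many choices of the sites. Flipping given $K$ sites changes probabilities by a factor of at most $a^{-K}$.

(ii) By \eqref{eq:arm} and the BK inequality, $K+1$ disjoint open paths cross the annulus with probability at most $n^{-\gamma(K+1)/10}$. Apply Menger's theorem.

(iii) If there are $j\ge2$ such clusters, then the annulus has $j$ disjoint open crossings and $j$ disjoint closed crossings. One of the two colours has density at most $1/2$. By RSW and BK, the probability is at most $e^{-cj}$.
\end{proof}

We call a set as in (ii) a \emph{cut}.

\begin{lem}\label{lem:count}
Let $j\in\{1,4\}$ and $d\le C(n\wedge L_{p})$. The number of $v\in\Lambda_{d}$ for which the $j$-arm event from $v$ to $\partial\Lambda_{d}(v)$ occurs is $\prec d^{2-\alpha_{j}}$.
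\end{lem}

\begin{proof}
We bound the $q$-th moment for each fixed $q$. Order $q$ sites so that each $v_{i}$ is closest to $\{v_{1},\dots,v_{i-1}\}$ among the remaining ones. Let $\delta_{i}$ be this distance, truncated to $[1,d]$, and put $\delta_{1}=d$. This is Prim's construction of a minimal spanning tree. Hence, for $1\le s<d$, joining sites at distance at most $s$ produces exactly $\kappa(s)=\#\{i:\delta_{i}>s\}$ components.

Mark the numbers $1$, $d$, and all pairwise distances between them. Let $s<s'$ be consecutive marks with $s'>10s$. The sites then fall into $\kappa(s)$ classes of diameter at most $s$, at mutual distance at least $s'$. Choose a site $v$ in each class and consider the annulus $\Lambda_{s'/3}(v)\setminus\Lambda_{2s}(v)$. All these annuli, over all classes and all such pairs of marks, are disjoint. Since the number of marks is bounded, \eqref{eq:arm} shows that all $q$ arm events occur with probability at most
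\[
n^{o(1)}\exp\Bigl(-\alpha_{j}\int_{1}^{d}\kappa(s)\frac{ds}{s}\Bigr)=n^{o(1)}\prod_{i=1}^{q}\delta_{i}^{-\alpha_{j}}.
\]
Summing over $v_{q},\dots,v_{1}$ in turn, and over the $q!$ orders, bounds the moment by $n^{o(1)}d^{q(2-\alpha_{j})}$. Markov's inequality finishes the proof.
\end{proof}

\section{Resistance estimates}\label{sec:res}

In this section, we show that resistances have their critical order at all scales below $L_{p}$. An edge is called open if both of its endpoints are. Let $E_{\omega}(f;\Lambda)$ be the sum of $|f(x)-f(y)|^{2}$ over the open edges $xy$ in $\Lambda$, and let $E_{\omega}(f)$ be the sum over all open edges. Write $\osc_{\ell}(f;z)$ for the maximum of $|f(x)-f(y)|$ over pairs joined by an open path in $\Lambda_{\ell}(z)$.

\begin{dfn}
We let $\Res_{\ell}(z)$ be the least constant such that
\[
\osc_{\ell}(f;z)^{2}\le\Res_{\ell}(z)\,E_{\omega}(f;\Lambda_{2\ell}(z))\quad\text{for all }f.
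\]
We let $\Cp_{\ell}(z)$ be the minimum of $E_{\omega}(\varphi)$ over functions $0\le\varphi\le1$ that equal $1$ on $\Lambda_{\ell}(z)$ and vanish outside $\Lambda_{2\ell}(z)$. We omit $z$ when $z=0$. Finally, $\varrho_{\ell}$ is the largest effective resistance between two sites of an open cluster that is entirely contained in $\Lambda_{\ell}$.
\end{dfn}

\begin{prop}\label{prop:res}
Uniformly in $p\in[a,1-a]$ and $1\le\ell\le n$,
\[
\Res_{\ell}\prec\ell^{\beta}(1+\ell/L_{p})^{4},\qquad\Cp_{\ell}\prec\ell^{-\beta}(1+\ell/L_{p})^{4}.
\]
\end{prop}

\subsection{Changes of scale}

Both $\Res_{\ell}$ and $\Cp_{\ell}$ are always at most $C\ell^{2}$. We call these the trivial bounds.

\begin{lem}\label{lem:chain}
Let $10\le s\le\ell\le n$. There is a random variable $W\prec(\ell/s)^{2}$ such that $\osc_{\ell}(f;0)\le W\max_{z\in\Lambda_{\ell}}\osc_{s}(f;z)$ for all $f$. Moreover, if $2s\le\ell$, $\Res_{s}\prec s^{\beta}$ and $\Cp_{s}\prec s^{-\beta}$, then
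\[
\Res_{\ell}\prec(\ell/s)^{4}\ell^{\beta},\qquad\Cp_{\ell}\prec(\ell/s)^{4}\ell^{-\beta}.
\]
\end{lem}

\begin{proof}
Cover $\Lambda_{\ell}$ by $O((\ell/s)^{2})$ boxes $\Lambda_{s/4}(z)$ with $z\in\Lambda_{\ell}$. Each edge of an open path in $\Lambda_{\ell}$ lies in a cluster of some $\Lambda_{s}(z)$ that meets $\Lambda_{s/2}(z)$. If that cluster misses $\partial\Lambda_{s}(z)$, then it contains the whole path. Otherwise, the endpoints of the path are joined by a chain of overlapping clusters of the kind counted in Lemma \ref{lem:basic}(iii). A shortest chain uses each cluster once. This proves the first assertion, and hence the bound on $\Res_{\ell}$.

For $\Cp_{\ell}$, take the maximum of the minimizers for $\Cp_{s}(z)$. The energy of a maximum is at most the sum of the energies, and $\beta\le2$.
\end{proof}

\begin{lem}\label{lem:local}
If $\ell\le n\wedge L_{p}$ and $\varrho_{\ell}\prec\ell^{\beta}$, then $\Res_{\ell}\prec\ell^{\beta}$.
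\end{lem}

\begin{proof}
Fix $\gamma>0$ and let $s=n^{-\gamma}\ell$. Suppose that $s\ge10$. For $z\in\Lambda_{\ell}$, close a cut in $\Lambda_{\ell}(z)\setminus\Lambda_{s}(z)$. Sites that were joined in $\Lambda_{s}(z)$ now lie in a common cluster contained in $\Lambda_{\ell}(z)$. By Lemma \ref{lem:basic}(i), the resistance between them in that cluster is $\prec\ell^{\beta}$. Since $\Lambda_{\ell}(z)\subseteq\Lambda_{2\ell}$, Lemma \ref{lem:chain} gives $\Res_{\ell}\prec n^{4\gamma}\ell^{\beta}$. If $s<10$, the trivial bound gives the same conclusion. As $\gamma$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The critical case}

\begin{lem}\label{lem:crit}
Proposition \ref{prop:res} holds for $p=1/2$.
\end{lem}

\begin{proof}
Fix $\gamma>0$. By the trivial bounds, we may assume that $\ell\ge40n^{\gamma}$. For $R\ge10\ell$, RSW and the Harris inequality show that a given site of $\partial\Lambda_{\ell}$ is adjacent to an open path to $\partial\Lambda_{R}$, lying outside $\Lambda_{\ell}$, with probability at least $c\ell^{-C}\pi_{1}(R)$. So $\PP_{1/2}(\mathcal{A})\le C\ell^{C}\PP_{\mathrm{IIC}}(\mathcal{A})$ for each event $\mathcal{A}\subseteq\{0\leftrightarrow\partial\Lambda_{\ell}\}$ determined by $\Lambda_{\ell}$. By \ref{P6}, for all $\eta,A>0$,
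\begin{equation}\label{eq:point}
\PP_{1/2}\bigl(0\leftrightarrow\partial\Lambda_{\ell},\ S_{\ell}\notin[\ell^{\beta-\eta},\ell^{\beta+\eta}]\bigr)\le C_{\eta,A}\,\ell^{-A}.
\end{equation}

We first bound $\varrho_{\ell}$. Fix $x,z\in\Lambda_{\ell}$. Consider the event that the cluster $\mathcal{K}$ of $x$ lies in $\Lambda_{\ell}$, that $z$ is its lexicographically largest site, and that the resistance between $x$ and $z$ exceeds $(3\ell)^{\beta+\eta}$. This event does not depend on the half-plane $\{y:y_{1}\ge z_{1}+2\}$. With probability at least $c\ell^{-C}$, that half-plane contains an open path from $z+(2,0)$ to distance $10\ell$. When both events occur, open the site $z+(1,0)$. Its only neighbour in $\mathcal{K}$ is $z$. Thus $x$ is now joined to $\partial\Lambda_{3\ell}(x)$, but only through $z$, and the resistance from $x$ to $\partial\Lambda_{3\ell}(x)$ exceeds $(3\ell)^{\beta+\eta}$. Flipping a fixed site preserves $\PP_{1/2}$. By \eqref{eq:point}, the first event therefore has superpolynomially small probability. Summing over $x,z$ and using the triangle inequality for resistances, we obtain $\varrho_{\ell}\prec\ell^{\beta}$. Lemma \ref{lem:local} now bounds $\Res_{\ell}$.

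For the capacity, let $s=n^{-\gamma}\ell/4$ and $z\in\Lambda_{\ell}$, and take a cut $Y$ in $\Lambda_{\ell/4}(z)\setminus\Lambda_{s}(z)$. By \eqref{eq:point}, each $y\in Y$ admits a function $0\le\varphi_{y}\le1$ that is supported in $\Lambda_{\ell/4}(y)$, equals $1$ at $y$, and has energy $\prec\ell^{-\beta}$. (If $y$ is not joined to $\partial\Lambda_{\ell/4}(y)$, use the indicator of its cluster.) Let $O$ consist of $\Lambda_{s}(z)$ and the sites joined to it by open paths avoiding $Y$. Every open edge leaving $O$ ends in $Y$. So the maximum of $1_{O}$ and the $\varphi_{y}$ has energy at most $\sum_{y}E_{\omega}(\varphi_{y})$. It equals $1$ on $\Lambda_{s}(z)$ and vanishes outside $\Lambda_{\ell/2}(z)$. A further maximum over $O(n^{2\gamma})$ centres $z$ gives $\Cp_{\ell}\prec n^{2\gamma}\ell^{-\beta}$. Let $\gamma\to0$.
\end{proof}

\subsection{Stability under a change of density}

\begin{proof}[Proof of Proposition \ref{prop:res}]
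Fix $\gamma>0$ and put $M=n^{\gamma}$. It is enough to prove that
\begin{equation}\label{eq:claim}
\Res_{\ell}\prec\ell^{\beta}\quad\text{and}\quad\Cp_{\ell}\prec\ell^{-\beta}\qquad\text{whenever }\ell\le n\text{ and }M^{10}\ell\le L_{p}.
\end{equation}
Indeed, for general $\ell$ we then apply Lemma \ref{lem:chain} with $s=(\ell/2)\wedge M^{-10}L_{p}$, or the trivial bounds if $s<10$. This gives the proposition up to a factor $M^{40}$, and $\gamma$ is arbitrary.

Give the sites independent uniform labels in $[0,1]$, and call a site open at level $q$ if its label is at most $q$. Let $\omega^{-}\subseteq\omega^{+}$ be the configurations at levels $p\wedge\frac12$ and $p\vee\frac12$. One of them is critical. The condition in \eqref{eq:claim} says that
\begin{equation}\label{eq:window}
|p-\tfrac12|\le M^{-15/2}\ell^{-3/4}.
\end{equation}
We prove \eqref{eq:claim} for $\ell\le M^{i/2}$ by induction on $i$; the number of steps depends only on $\gamma$. Below, we discard events of probability $O(n^{-A})$, where $A$ is arbitrary. The word \emph{bounded} means bounded by a constant that does not depend on $n$.

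If $\ell\le M^{2}$, the expected number of sites of $\Lambda_{3\ell}$ at which $\omega^{-}$ and $\omega^{+}$ differ is $O(M^{-5})$. The number of such sites is thus bounded, and Lemmas \ref{lem:basic}(i) and \ref{lem:crit} apply. Now let $\ell>M^{2}$. Fix $0<\gamma'\le\gamma/4$ and set
\[
m=n^{\gamma'},\qquad r=\ell/M,\qquad s=r/m.
\]
By the induction hypothesis and Lemma \ref{lem:crit}, the bounds in \eqref{eq:claim} hold for both $\omega^{-}$ and $\omega^{+}$ at all scales up to $100r$.

\emph{Step 1: few connections change.}
Cover $\Lambda_{10\ell}$ by boxes $\Lambda_{s}(x)$, with $x$ in a grid of spacing $s$. For each $x$, choose a cut $Z_{x}\subseteq\Lambda_{r}(x)\setminus\Lambda_{s}(x)$ for $\omega^{+}$, of bounded size and depending only on $\omega^{+}$. Let $Z$ be the union of these cuts. It has $O(M^{2}m^{2})$ sites, of which $O(m^{2})$ lie in any box of radius $r$. An $\omega^{+}$-open path that meets $\Lambda_{10\ell}$ and avoids $Z$ has diameter at most $2r$.

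Call two distinct sites of $Z$ \emph{linked} if they are joined by an open path containing no other site of $Z$. As the level $q$ decreases from $p\vee\frac12$ to $p\wedge\frac12$, each open site closes at rate $1/q$, conditionally on the past. Call $v\in\Lambda_{9\ell}$ \emph{effective} if its closure makes some linked pair unlinked.

Suppose that $v\notin Z$ is effective, and let $d\le3r$ be its distance from $Z$. At the moment of closure, $v$ has four alternating arms to distance $d-1$, since otherwise the link could be rerouted inside $\Lambda_{d-1}(v)$. Apply Lemma \ref{lem:count} at dyadic scales, simultaneously for all centres in $\Lambda_{10\ell}$. At any fixed level, outside an event of superpolynomially small probability, the number of sites whose closure would be effective is then at most $M^{3}r^{3/4}$. The expected number of closures in $\Lambda_{9\ell}$ at levels where this bound fails is also superpolynomially small. By \eqref{eq:window}, the number of other effective closures is dominated by a Poisson variable with mean $O(M^{-4})$. Hence the number of effective sites is bounded.

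For each effective $v$, choose a grid point $x$ with $v\in\Lambda_{s}(x)$. Let $Y$ be the union of the corresponding cuts $Z_{x}$, so that $\#Y$ is bounded. Let $\omega^{*}$ be obtained from $\omega^{+}$ by closing $Y$, and let $\mathcal{C}$ be the union of the clusters of $\omega^{*}$ with diameter greater than $2r$. By construction, $\mathcal{C}$ contains no effective site.

Suppose that $z,z'\in Z\cap\mathcal{C}\cap\Lambda_{8\ell}$ are linked in $\omega^{+}$. Every path realizing this link avoids $Y$, so it lies in $\mathcal{C}\cap\Lambda_{9\ell}$. Therefore $z$ and $z'$ remain linked in $\omega^{-}$. Splitting a path at its visits to $Z$, we obtain the following.
\begin{itemize}
\item[$(*)$] If two distinct sites of $Z\cap\mathcal{C}$ are joined in $\omega^{*}$ within a box $\Lambda_{R}(x)\subseteq\Lambda_{7\ell}$, then they are joined in $\omega^{-}$ within $\Lambda_{R+3r}(x)$.
\end{itemize}

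\emph{Step 2: interpolation.}
For $z\in Z\cap\mathcal{C}$, multiply the minimizer for $\Cp_{2r}(z)$ in $\omega^{+}$ by the indicator of the $\omega^{*}$-cluster of $z$ in $\Lambda_{5r}(z)$. Call the product $\psi_{z}$. Then $E_{\omega^{*}}(\psi_{z})\prec r^{-\beta}$. Each $x\in\mathcal{C}\cap\Lambda_{6\ell}$ is joined to $Z$ in $\omega^{*}$ within $\Lambda_{2r}(x)$, so $\sum_{z}\psi_{z}(x)\ge1$. Given a function $f$, define
\[
\tilde f=\frac{\sum_{z}f(z)\psi_{z}}{\sum_{z}\psi_{z}}\qquad\text{on }\mathcal{C}\cap\Lambda_{6\ell}.
\]
Let $xy$ be an edge of this set. By $(*)$, all the sites $z$ with $\psi_{z}(x)+\psi_{z}(y)>0$ are joined to each other in $\omega^{-}$ within $\Lambda_{14r}(x)$. Writing $o(x)$ for $\osc_{14r}(f;x)$ in $\omega^{-}$, we get
\[
|\tilde f(y)-\tilde f(x)|
=\frac{\bigl|\sum_{z}(f(z)-\tilde f(x))(\psi_{z}(y)-\psi_{z}(x))\bigr|}{\sum_{z}\psi_{z}(y)}
\le o(x)\sum_{z}|\psi_{z}(y)-\psi_{z}(x)|.
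\]
The last sum has $O(m^{2})$ nonzero terms. Also $o(x)^{2}\le\Res_{14r}(x)E_{\omega^{-}}(f;\Lambda_{28r}(x))$, where $\Res_{14r}(x)\prec r^{\beta}$, and each edge lies in $O(m^{2})$ of the boxes $\Lambda_{40r}(z)$. Squaring and summing, we find that, for all $f$,
\begin{equation}\label{eq:interp}
E_{\omega^{*}}(\tilde f;\mathcal{C}\cap\Lambda_{6\ell})\le m^{5}E_{\omega^{-}}(f).
\end{equation}
Since $\psi_{z}(z)=1$, we also have
\begin{equation}\label{eq:interp2}
|\tilde f(z)-f(z)|^{2}\le o(z)^{2}\le mr^{\beta}E_{\omega^{-}}(f),\qquad z\in Z\cap\mathcal{C}\cap\Lambda_{6\ell}.
\end{equation}

\emph{Step 3: the resistance.}
Let $\omega$ be the configuration at level $p$, and let $E_{\omega}(f)\le1$. Take a self-avoiding $\omega$-open path in $\Lambda_{\ell}$. Removing $Y$ splits it into boundedly many pieces, and $f$ changes by at most $1$ across each removed edge. On a piece of diameter at most $2r$, the squared change of $f$ is $\prec r^{\beta}$ by the induction hypothesis. A longer piece lies in $\mathcal{C}$ and meets $Z$. The same bound applies to it before its first site $z$ in $Z$, and after its last such site $z'$.

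It remains to compare $f(z)$ and $f(z')$. Suppose that $p>1/2$. By $(*)$, the sites $z,z'$ are equal or joined within $\Lambda_{2\ell}$ in the critical configuration $\omega^{-}\subseteq\omega$. Lemma \ref{lem:crit} gives $|f(z)-f(z')|^{2}\prec\ell^{\beta}$. Suppose instead that $p<1/2$. Then $\omega=\omega^{-}$, and $\omega^{*}$ differs from a critical configuration at boundedly many sites. So $\Res_{\ell}\prec\ell^{\beta}$ in $\omega^{*}$. Apply this to $\tilde f$, extended by zero. With \eqref{eq:interp} and \eqref{eq:interp2}, it gives $|f(z)-f(z')|^{2}\prec m^{5}\ell^{\beta}$.

These bounds hold simultaneously for all $f$ and all paths. Since $\gamma'$ is arbitrary, we obtain $\varrho_{\ell}\prec\ell^{\beta}$, and Lemma \ref{lem:local} yields $\Res_{\ell}\prec\ell^{\beta}$.

\emph{Step 4: the capacity.}
For $p<1/2$, the bound follows from Lemma \ref{lem:crit} by monotonicity. Let $p>1/2$ and $u=\ell/(\#Y+1)$. There is $R\in[\ell,2\ell-u]$ such that no $y\in Y$ satisfies $R<|y|\le R+u$. Take a maximum of boundedly many minimizers for $\Cp_{u/10}$ in the critical configuration $\omega^{-}$. This produces a function $0\le f\le1$ that equals $1$ on $\Lambda_{R+u/3}$, vanishes outside $\Lambda_{R+2u/3}$, and satisfies $E_{\omega^{-}}(f)\prec\ell^{-\beta}$.

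Extend $\tilde f$ by zero to $\mathcal{C}\setminus\Lambda_{6\ell}$. On every other cluster of $\omega^{*}$, and at every $\omega^{*}$-closed site, set $\tilde f=1$ if the cluster or site meets $\Lambda_{R+u/2}$, and $\tilde f=0$ otherwise. Since $r=o(u)$, the extension equals $1$ on $\Lambda_{R+1}$ and vanishes outside $\Lambda_{R+u-1}$. The edges at $Y$ therefore carry no energy. By \eqref{eq:interp}, the capacity in $\omega^{+}$ satisfies
\[
\Cp_{\ell}\le E_{\omega^{+}}(\tilde f)=E_{\omega^{*}}(\tilde f)\prec m^{5}\ell^{-\beta}.
\]
Letting $\gamma'\to0$ completes the induction.
\end{proof}

\section{The generator at a fixed frequency}\label{sec:waves}

We now work on $\TT_{N}$. After decomposing the generator by frequencies, we construct test functions in Section \ref{sec:upper} and prove the matching lower bound in Section \ref{sec:lower}.

\subsection{The decomposition}

For a complex function $F$ of the configuration, let $I(F)=\sum_{v}\EE_{p}[\Var_{v}F]$, where $\Var_{v}$ is the variance with respect to the state of $v$. If $\omega'$ is an $\varepsilon$-resampling of $\omega$, the Fourier--Walsh expansion gives
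\begin{equation}\label{eq:walsh}
\Var F\le I(F),\qquad\EE|F(\omega)-F(\omega')|^{2}\le2\varepsilon I(F).
\end{equation}
Write $\|\cdot\|$ for the norm in $L^{2}(\nu)$. The Dirichlet form of $(X_{t},\omega_{t})$ is
\[
\form(f)=\frac{1}{N^{2}}\Bigl(\frac16\,\EE_{p}\bigl[E_{\omega}(f(\cdot,\omega))\bigr]+\mu\sum_{x}I(f(x,\cdot))\Bigr).
\]
A \emph{frequency} is an element $k$ of $(2\pi/N)\ZZ^{2}\cap(-\pi,\pi]^{2}$. Put $e_{k}(x)=e^{ik\cdot x}$ and $(\tau_{x}\omega)(v)=\omega(x+v)$. The generator commutes with translations, so $L^{2}(\nu)$ is the orthogonal sum of the invariant subspaces
\[
\mathcal{H}_{k}=\{f:\ f(x,\omega)=e_{k}(x)F(\tau_{x}\omega)\text{ for some }F\}.
\]
For $f\in\mathcal{H}_{k}$, we have $\|f\|^{2}=\EE|F|^{2}$ and $\form(f)\ge\mu I(F)$. By translation invariance, the expected contribution of any one edge to $E_{\omega}(f(\cdot,\omega))$ is at most $6\form(f)$.

Let $\lambda(k)$ be the minimum of $\form(f)/\|f\|^{2}$ over $\mathcal{H}_{k}$. If $\lambda(k)\le\theta\mu$ with $\theta\le1/2$, then by \eqref{eq:walsh} a minimizer can be normalized so that
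\begin{equation}\label{eq:norm}
\EE F=1,\qquad\EE|F-1|^{2}\le I(F)\le2\theta,\qquad\form(f)\le2\lambda(k).
\end{equation}

\subsection{Construction of test functions}\label{sec:upper}

The next lemma turns a static variational problem into a dynamical test function.

\begin{lem}\label{lem:static}
Let $0<\varepsilon<1-p$, and define
\[
J(\omega)=\min_{g}\Bigl\{E_{\omega}(g)+\frac{\mu}{\varepsilon}\sum_{x}|g(x)-e_{k}(x)|^{2}\Bigr\}.
\]
There is $f\in L^{2}(\nu)$ such that $\form(f)+\mu\|f-e_{k}\|^{2}\le2N^{-2}\,\EE_{p+\varepsilon}[J]$.
\end{lem}

\begin{proof}
Let $g_{\omega}$ be the minimizer. Write $\omega^{v}$ and $\omega_{v}$ for $\omega$ with $v$ opened and closed, respectively. The functional being minimized is quadratic in $g$ and increasing in $\omega$. Evaluating the functional for $\omega_{v}$ at $g_{\omega^{v}}$, we obtain
\[
J(\omega^{v})\ge J(\omega_{v})+\frac{\mu}{\varepsilon}\sum_{x}|g_{\omega^{v}}(x)-g_{\omega_{v}}(x)|^{2}.
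\]
By Russo's formula and the mean value theorem, there is $q\in[p,p+\varepsilon]$ such that
\[
\mu\sum_{v,x}\EE_{q}|g_{\omega^{v}}(x)-g_{\omega_{v}}(x)|^{2}\le\varepsilon\frac{d}{dq}\EE_{q}[J]\le\EE_{p+\varepsilon}[J].
\]
Let $\zeta$ be an independent configuration of density $(q-p)/(1-p)$, so that $\omega\vee\zeta$ has density $q$. Define $f(x,\omega)$ by averaging $g_{\omega\vee\zeta}(x)$ over $\zeta$. Since $E_{\omega}\le E_{\omega\vee\zeta}$, Jensen's inequality bounds the two terms of $N^{2}\form(f)$ by $\frac16\EE_{q}[J]$ and $\frac14\EE_{p+\varepsilon}[J]$. It also bounds $N^{2}\mu\|f-e_{k}\|^{2}$ by $\varepsilon\EE_{q}[J]$. Finally, $\EE_{q}[J]\le\EE_{p+\varepsilon}[J]$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $\eta>0$ and $N\ge20\xi$. For each frequency $k$, there is $f\in L^{2}(\nu)$ such that
\[
\form(f)+\mu\|f-e_{k}\|^{2}\le C\xi^{\eta}D|k|^{2}.
\]
\end{prop}

\begin{proof}
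We bound $J$ by choosing $g$. Regard each closed site as a cluster, and let $d(x)$ be the diameter of the cluster of $x$.

Suppose first that $p<1/2$ and $\xi=L_{p}$. Take $\varepsilon=\xi^{-3/4}/2$, so that $p+\varepsilon<1/2$ and $L_{p+\varepsilon}\asymp\xi$. On each cluster, let $g$ be constant and equal to the value of $e_{k}$ at one of its sites. Then $E_{\omega}(g)=0$, and \ref{P1} gives
\[
N^{-2}\EE_{p+\varepsilon}[J]\le C\mu\xi^{3/4}|k|^{2}\,\EE_{p+\varepsilon}[d(0)^{2}]\le C\mu\xi^{3/4+91/48+\eta}|k|^{2}=C\xi^{\eta}D|k|^{2}.
\]

In all other cases, $D=\xi^{-\beta}\ge\mu\xi^{127/48}$. Take $\varepsilon=a\xi^{-3/4}/2$ and $\ell=\lceil\xi\rceil$. Then $p+\varepsilon\le1-a/2$ and $L_{p+\varepsilon}\ge c\xi$. Define $g$ as before on clusters of diameter at most $\ell$. Cover $\TT_{N}$ by $O(N^{2}/\ell^{2})$ boxes $\Lambda_{\ell}(z)$ with $\ell$-separated centres, and let $\varphi_{z}$ be the minimizer for $\Cp_{\ell}(z)$. On the remaining clusters, set $g=\sum_{z}e_{k}(z)\varphi_{z}/\sum_{z}\varphi_{z}$. Only boundedly many $\varphi_{z}$ are nonzero on any edge, so
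\[
E_{\omega}(g)\le C|k|^{2}\ell^{2}\sum_{z}\Cp_{\ell}(z),\qquad|g(x)-e_{k}(x)|\le C|k|\,(d(x)\wedge\ell).
\]
Proposition \ref{prop:res}, with $a/2$ in place of $a$, and the trivial bound give $\EE_{p+\varepsilon}[\Cp_{\ell}]\le C\xi^{-\beta+\eta}$. By \eqref{eq:arm}, we have $\EE_{p+\varepsilon}[(d(0)\wedge\ell)^{2}]\le C\xi^{91/48+\eta}$. Hence
\[
N^{-2}\EE_{p+\varepsilon}[J]\le C\xi^{\eta}(\xi^{-\beta}+\mu\xi^{127/48})|k|^{2}.
\]
In both cases, Lemma \ref{lem:static} completes the proof.
\end{proof}

\subsection{The lower bound on the spectrum}\label{sec:lower}

We start with a bound that is sufficient at bounded scales.

\begin{lem}\label{lem:easy}
For every frequency $k$, we have $\lambda(k)\ge c\mu|k|^{2}$.
\end{lem}

\begin{proof}
We may assume that $\lambda(k)\le\mu/2$ and, by symmetry, that $|k_{1}|=|k|$. Take $f$ as in \eqref{eq:norm} and let $x=(1,0)$. Then
\[
|e^{ik_{1}}-1|\le|f(x,\omega)-f(0,\omega)|+|F(\tau_{x}\omega)-1|+|F(\omega)-1|.
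\]
Square this and integrate over the event that $0$ and $x$ are open. We get $p^{2}|k|^{2}\le C(\form(f)+I(F))\le C\lambda(k)/\mu$.
\end{proof}

The following is the main estimate.

\begin{prop}\label{prop:block}
Let $0<\eta\le1/100$. There exist $c,c_{0},\ell_{0}>0$ such that the following hold for all integers $\ell\ge\ell_{0}$ and all frequencies with $0<|k|\le c_{0}/\ell$.
\begin{enumerate}[label=(\roman*)]
\item If $|p-1/2|\le\ell^{-3/4-\eta}$, then $\lambda(k)\ge c\min\{\mu,\ |k|^{2}\ell^{-4\eta}(\ell^{-\beta}\wedge\mu\ell^{127/48})\}$.
\item If $p-1/2\ge\ell^{-3/4+\eta}$, then $\lambda(k)\ge c\min\{\mu,\ |k|^{2}\ell^{-\beta-3\eta}(1+\ell/L_{p})^{-4}\}$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose, in this order, a small absolute constant $\delta$, a large integer $Q$, a small $\theta$, and a large $\ell_{0}$. Put $b=Q\ell$ and $c_{0}=10^{-3}/Q$, so that $|k|b\le10^{-3}$. We may assume that $\lambda(k)\le\theta\mu$ and, by symmetry, that $k_{1}=|k|$. Take $f$ and $F$ as in \eqref{eq:norm}, and write $u=\operatorname{Im}f$.

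Let $R=\lfloor1/(8|k|b)\rfloor$, and consider the blocks $B_{j}=bj+[0,b)^{2}$ for $j$ in the rectangle $\{0,\dots,4R\}\times\{0,\dots,R\}$. Since $|k|\ge2\pi/N$, these blocks and their neighbourhoods used below do not wrap around the torus.

Generate $\omega$ from uniform labels $U$. Let $U'$ be an $\varepsilon$-resampling of the labels, where $\varepsilon=\ell^{-3/4+\eta}$ in case (i) and $\varepsilon=0$ in case (ii). Let $\omega'$ be the configuration of $U'$ at level $p$. Let $A_{x}$ be the event that, in $U'$, the site $x$ is joined to $\partial\Lambda_{3\ell}(x)$ at level $p\wedge\frac12$. Define
\[
h(x)=\PP(A_{x}\mid U),\qquad H_{j}=\sum_{x\in B_{j}}h(x),\qquad V=\ell^{2}\pi_{1}(\ell)=\ell^{91/48+o(1)}.
\]
Let $m_{j}$ be a median of $u(\cdot,\omega)$ on $B_{j}$ with respect to the weights $h$, and put $m_{j}=0$ if $H_{j}=0$. We show that neighbouring medians are close, while the medians at the two ends of the rectangle are far apart.

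\emph{Step 1: most blocks are good.}
By \ref{P1}, we have $\EE H_{j}\ge cQ^{2}V$. The field $h$ has range of dependence $6\ell$, so \ref{P3} and Jensen's inequality give $\Var H_{j}\le CQ^{2}V^{2}$. Thus $\PP(H_{j}<V)\le\delta/20$ once $Q$ is large.

Tile the lattice by squares of side $\ell$. Let $G_{j}$ be the event that every horizontal or vertical rectangle of three consecutive squares in $\Lambda_{4b}(bj)$ has a long open crossing in $\omega'$. These crossings form a connected set, which contains a circuit around each square meeting $\Lambda_{2b}(bj)$. So if $x,y\in\Lambda_{2b}(bj)$ and $A_{x}\cap A_{y}\cap G_{j}$ occurs, then $x$ and $y$ are joined in $\omega'$ within $\Lambda_{4b}(bj)$.

The conditional probability of each crossing, given $U$, exceeds an absolute constant with probability tending to $1$ as $\ell\to\infty$. In case (ii), this is \ref{P2}. In case (i), \ref{P2} allows us to replace the level $p$ by $1/2$. The variance of the conditional probability is then the covariance in \ref{P4} with parameter $1-(1-\varepsilon)^{2}$, and its mean is bounded below by RSW.

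Given $U$, the labels $U'$ are independent, so the Harris inequality applies. It gives a constant $c_{1}=c_{1}(Q)>0$ such that $\PP(G_{j}\mid U)\ge c_{1}$ with probability tending to $1$. It also gives
\begin{equation}\label{eq:fkg}
\PP(A_{x}\cap A_{y}\cap G_{j}\mid U)\ge h(x)h(y)\,\PP(G_{j}\mid U).
\end{equation}

Set $\rho=\ell^{\beta+\eta}(1+\ell/L_{p})^{4}$. Let $T_{j}$ be the event that $\Res_{4b}(bj)\le\rho$ in $\omega'$ and that $A_{x}$ occurs for at most $\ell^{\eta}V$ sites $x\in\Lambda_{2b}(bj)$. By Proposition \ref{prop:res} and Lemma \ref{lem:count} (at level $1/2$), we have $\PP(T_{j}^{c})\le\ell^{-10}$ for large $\ell$. Call $j$ \emph{good} if
\[
H_{i}\ge V\ \text{ for }|i-j|\le1,\qquad\PP(G_{j}\mid U)\ge c_{1},\qquad\PP(T_{j}^{c}\mid U)\le\ell^{-5}.
\]
For large $\ell_{0}$, this has probability at least $1-\delta$. It depends only on the labels $U$ in $\Lambda_{8b}(bj)$.

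\emph{Step 2: neighbouring medians.}
Let $j$ be good and $|i-j|=1$. By the definition of a median, the pairs $(x,y)\in B_{i}\times B_{j}$ with $|u(x,\omega)-u(y,\omega)|\ge|m_{i}-m_{j}|$ have total weight $\sum h(x)h(y)\ge V^{2}/4$. For large $\ell$, we also have $b^{4}\ell^{-5}\le c_{1}V^{2}/8$. Hence \eqref{eq:fkg} yields
\[
\frac{c_{1}V^{2}}{8}(m_{i}-m_{j})^{2}\le\EE\Bigl[1_{G_{j}\cap T_{j}}\sum_{x\in B_{i},\,y\in B_{j}}1_{A_{x}\cap A_{y}}|f(x,\omega)-f(y,\omega)|^{2}\Bigm|U\Bigr].
\]
On $A_{x}\cap A_{y}\cap G_{j}\cap T_{j}$, we pass from $(x,\omega)$ to $(y,\omega)$ through $(x,\omega')$ and $(y,\omega')$. This bounds the squared difference by three times
\[
|f(x,\omega)-f(x,\omega')|^{2}+\rho\,E_{\omega'}\bigl(f(\cdot,\omega');\Lambda_{8b}(bj)\bigr)+|f(y,\omega')-f(y,\omega)|^{2}.
\]
On $T_{j}$, each of $x$ and $y$ takes at most $\ell^{\eta}V$ values. Taking expectations and using \eqref{eq:walsh}, we obtain
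\begin{equation}\label{eq:step}
\EE\bigl[(m_{i}-m_{j})^{2};\ j\text{ good}\bigr]\le C\ell^{2\eta}b^{2}\Bigl(\frac{\varepsilon}{\mu V}+\rho\Bigr)\form(f).
\end{equation}

\emph{Step 3: the medians follow the wave.}
Let $(K_{t})$ be the semigroup that resamples each label at rate $1$. Its Dirichlet form is $I$, extended to functions of the labels. Let $A$ be the event that $0$ is joined to $\partial\Lambda_{3\ell}$ at level $1/2$. By \ref{P5},
\[
\int_{0}^{\infty}e^{-t}\,\EE[1_{A}K_{t}1_{A}]\,dt\le C\pi_{1}(\ell)^{2}.
\]
The left-hand side is the quadratic form of the resolvent at $1_{A}$. So the Cauchy--Schwarz inequality gives, for every real function $\Phi$ of the labels,
\[
\EE[1_{A}\Phi]\le C\pi_{1}(\ell)\bigl(\EE\Phi^{2}+I(\Phi)\bigr)^{1/2}.
\]
Take $\Phi=K_{t}|F-1|$ with $e^{-t}=1-\varepsilon$. The quantity in parentheses is increased neither by $K_{t}$ nor by taking the modulus. Since $h(0)\le K_{t}1_{A}$, it follows from \eqref{eq:norm} that
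\[
\EE\bigl[h(0)|F-1|\bigr]\le C\pi_{1}(\ell)\sqrt{\theta}.
\]
By Markov's inequality, with probability at least $1-\delta-CQ^{2}\sqrt{\theta}$ we have both $H_{j}\ge V$ and
\[
\sum_{x\in B_{j}}h(x)|F(\tau_{x}\omega)-1|\le V/100.
\]
In that case, the sites with $|F(\tau_{x}\omega)-1|\le1/25$ carry at least three quarters of the weight of $B_{j}$. As $|k|b\le10^{-3}$, this implies
\begin{equation}\label{eq:acc}
|m_{j}-\sin(k\cdot bj)|\le1/20.
\end{equation}
We choose $\delta$ and $\theta$ so small that \eqref{eq:acc} fails with probability at most $1/32$.

\emph{Step 4: crossing the rectangle.}
Consider self-avoiding paths of $R+1$ blocks that start in the top row, with diagonal steps allowed. There are at most $(4R+1)8^{R}$ of them. Since goodness has bounded range of dependence, a given path has at least half of its blocks not good with probability at most $2^{R+1}\delta^{c(R+1)}$, where $c$ is absolute. So for small $\delta$, with probability at least $3/4$, every top-bottom path contains at least $(R+1)/2$ good blocks. By planar duality and Menger's theorem, there are then at least $(R+1)/2$ disjoint left-right paths of good blocks.

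By Markov's inequality, with probability at least $3/4$, the estimate \eqref{eq:acc} fails for at most $(R+1)/4$ blocks of the two extreme columns. With probability at least $1/2$, we thus have at least $(R+1)/4$ disjoint good paths that satisfy \eqref{eq:acc} at both ends.

In the left column $|k\cdot bj|\le0.125$, and in the right column $0.37\le k\cdot bj\le0.625$. So $m_{j}$ increases by at least $1/10$ along each of these paths. They have $O(R^{2})$ steps in total. By the Cauchy--Schwarz inequality, the sum of $(m_{i}-m_{j})^{2}$ over their steps is at least an absolute constant. Summing \eqref{eq:step} over the rectangle, and using $Rb\le1/|k|$ and \eqref{eq:norm}, we conclude that
\[
c|k|^{2}\le\ell^{2\eta}\Bigl(\frac{\varepsilon}{\mu V}+\rho\Bigr)\lambda(k).
\]
In case (i), we have $\varepsilon/V\le\ell^{-127/48+2\eta}$ for large $\ell$, and $\rho\le16\ell^{\beta+\eta}$. In case (ii), we have $\varepsilon=0$. Both assertions follow.
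\end{proof}

\begin{thm}\label{thm:disp}
For each $\eta>0$ there is $c>0$ such that $\lambda(k)\ge c\min\{\mu,\ \xi^{-\eta}D|k|^{2}\}$ for every frequency $k\ne0$.
\end{thm}

\begin{proof}
It suffices to prove the bound with $15\eta$ in place of $\eta$, for $\eta\le1/100$. Take $\ell=\lfloor\xi^{1-2\eta}\wedge(c_{0}/|k|)\rfloor$. If $\ell\ge\ell_{0}$, then $|p-1/2|\le\xi^{-3/4}\le\ell^{-3/4-\eta}$ and $\ell^{-\beta}\ge\mu\ell^{127/48}$, and we use Proposition \ref{prop:block}(i). If $\ell<\ell_{0}$, we use Lemma \ref{lem:easy}. Since $127/48-4\eta\ge2$, in either case we obtain
\begin{equation}\label{eq:dyn}
\lambda(k)\ge c\mu\min\{1,\ |k|^{2}\xi^{127/48-10\eta}\}.
\end{equation}
This proves the theorem, unless $p>1/2$ and $\xi=L_{p}$.

In that remaining case, take $\ell=\lceil\ell_{0}\xi^{1+2\eta}\rceil$, so that $p-1/2=\xi^{-3/4}\ge\ell^{-3/4+\eta}$. If $|k|\le c_{0}/\ell$, then Proposition \ref{prop:block}(ii) gives $\lambda(k)\ge c\min\{\mu,|k|^{2}\xi^{-\beta-15\eta}\}$. If $|k|>c_{0}/\ell$, then \eqref{eq:dyn} gives $\lambda(k)\ge c\mu$, because $127/48-10\eta\ge2+4\eta$.
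\end{proof}

\section{Proof of the main results}\label{sec:proof}

It remains to translate Proposition \ref{prop:upper} and Theorem \ref{thm:disp} into statements about the chain.

\subsection{Proof of Theorem \ref{thm:main}}

We begin with the relaxation time. By \eqref{eq:walsh}, the spectral gap on $\mathcal{H}_{0}$ is at least $\mu$. Every other frequency satisfies $|k|\ge2\pi/N$. So Theorem \ref{thm:disp} gives the upper bound in \eqref{eq:rel}.

Conversely, $\omega(0)-p$ is an eigenfunction with eigenvalue $\mu$, and hence $\trel\ge1/\mu$. This suffices when $N<20\xi$, since $D\ge\mu\xi^{2}$. When $N\ge20\xi$, take $f$ from Proposition \ref{prop:upper} with $k=(2\pi/N,0)$. Then
\[
1=\Var_{\nu}(e_{k})\le2\Var_{\nu}(f)+2\|f-e_{k}\|^{2}\le2\trel\bigl(\form(f)+\mu\|f-e_{k}\|^{2}\bigr)\le C\trel\,\xi^{\eta}DN^{-2}.
\]
This completes the proof of \eqref{eq:rel}.

For the lower bound in \eqref{eq:mix}, recall that $\tmix\ge(\log2)\trel$ for reversible chains. Moreover, if all sites are initially closed, then the number of open sites at time $t$ is binomial with parameters $N^{2}$ and $p(1-e^{-\mu t})$. By Chebyshev's inequality, the chain is not mixed while $e^{-\mu t}\ge C/N$. Together with $\trel\ge1/\mu$, this gives $\tmix\ge c\mu^{-1}\log N$.

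For the upper bound, fix an initial state and let $g_{t}$ be the density of $(X_{t},\omega_{t})$ with respect to $\nu$. Set $t_{0}=C\mu^{-1}\log N$ with $C$ large. The density of $\omega_{t_{0}}$ with respect to $\PP_{p}$ is at most $(1+e^{-\mu t_{0}}/a)^{N^{2}}\le2$. Hence $g_{t_{0}}\le2N^{2}$ and $\|g_{t_{0}}\|^{2}\le2N^{2}$. The projection of $g_{t}$ onto $\mathcal{H}_{k}$ is
\[
g_{t}^{(k)}(x,\omega)=N^{-2}\sum_{y}e^{-ik\cdot y}g_{t}(x+y,\tau_{-y}\omega).
\]
Since $g_{t}\ge0$, we have $|g_{t}^{(k)}|\le g_{t}^{(0)}$ pointwise. The gap on $\mathcal{H}_{0}$ gives
\[
\|g_{2t_{0}}^{(0)}-1\|^{2}\le2N^{2}e^{-2\mu t_{0}}\le1/16,
\]
and therefore $\|g_{2t_{0}}^{(k)}\|^{2}\le2$ for every $k$. By Theorem \ref{thm:disp},
\begin{align*}
\|g_{2t_{0}+t}-1\|^{2}&\le\frac1{16}+2\sum_{k\ne0}e^{-2t\lambda(k)}\\
&\le\frac1{16}+2N^{2}e^{-c\mu t}+2\sum_{j\in\ZZ^{2}\setminus\{0\}}\exp\Bigl(-\frac{ctD|j|^{2}}{\xi^{\eta}N^{2}}\Bigr).
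\end{align*}
The right-hand side is at most $1/4$ for $t=C(\xi^{\eta}N^{2}/D+\mu^{-1}\log N)$. The total variation distance is at most $\frac12\|g_{2t_{0}+t}-1\|$, so \eqref{eq:mix} follows. \qed

\subsection{Proof of Corollary \ref{cor:msd}}

Let $(P_{t})$ be the semigroup of the chain on $\TT_{N}$. For the stationary chain,
\[
\EE\,e^{ik\cdot(X_{t}-X_{0})}=\langle e_{k},P_{t}e_{k}\rangle\le e^{-t\lambda(k)}.
\]
The quadratic form $\langle f,f-P_{t}f\rangle$ is nonnegative and at most $\|f\|^{2}\wedge t\form(f)$. So for $t\ge1/\mu$ and $N\ge20\xi$, the function $f$ of Proposition \ref{prop:upper} gives
\[
1-\langle e_{k},P_{t}e_{k}\rangle\le2t\form(f)+2\|f-e_{k}\|^{2}\le C\xi^{\eta}Dt|k|^{2}.
\]
The walks on the torus and on the whole lattice can be coupled until they leave $\Lambda_{N/3}$. Fix $t$ and $k\in(-\pi,\pi)^{2}$, and let $N\to\infty$ along frequencies converging to $k$. Using Theorem \ref{thm:disp}, we obtain for the walk on the whole lattice
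\[
1-C\xi^{\eta}Dt|k|^{2}\le\EE\cos(k\cdot X_{t})\le\exp\bigl(-ct\min\{\mu,\xi^{-\eta}D|k|^{2}\}\bigr).
\]
Since $|X_{t}|$ is dominated by a Poisson variable, it has a finite second moment. Letting $k\to0$ along each coordinate axis proves the corollary. \qed

\end{document}
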